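\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ee}{\mathbf E}
\newcommand{\Pp}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fz}{\mathfrak z}
\newcommand{\PN}{\mathsf P_N}
\newcommand{\QN}{\mathsf Q_N}
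\newcommand{\eps}{\varepsilon}
\newcommand{\ONE}{\mathbb I}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}
\allowdisplaybreaks[1]

\begin{document}
\title{Polynomial mixing for the white-forced Vlasov--Poisson--Fokker--Planck system in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the long-time behavior of the Vlasov--Poisson--Fokker--Planck system on $\T^2\times\R^2$, driven by an external electric field that is white in time. The interaction is the exact Coulomb one, and there is no restriction on the size of the collision frequency, the force or the data. We prove that if sufficiently many, but finitely many, Fourier modes are forced, then there is a unique stationary measure, and it attracts all solutions at a polynomial rate of every order. The proof adapts the Foia\c s--Prodi and polynomial coupling scheme of Gao and Li~\cite{GL26}. The uniform-in-time bounds that it requires come from an interaction Morawetz estimate and a stochastic velocity averaging inequality.
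\end{abstract}

\tableofcontents

\section{Introduction}

The Vlasov--Poisson--Fokker--Planck (VPFP) system is a basic kinetic model of a collisional plasma. It governs the probability density $f(t,x,v)$ of electrons moving in a uniform background of ions. We consider it on $\T^2\times\R^2$ with a random external field:
\begin{equation}\label{eq:vpfp}
\partial_tf+v\cdot\nabla_xf+(E+\partial_t\zeta)\cdot\nabla_vf=\nu\dv_v(\nabla_vf+vf),\qquad
E=\nabla\Delta^{-1}(\rho-1),\qquad \rho=\int f\,dv .
\end{equation}
Here $\nu>0$ is the collision frequency, $\zeta(t,x)$ is Brownian in $t$ and smooth in $x$, and the noise is understood in the Stratonovich sense. The external field injects energy. Free streaming and the self-consistent field $E$ carry the fluctuations to small scales in phase space, where collisions remove them.

Our goal is to decide whether this balance selects a unique statistically stationary state, and how fast that state is reached. Stochastically forced kinetic equations are used as models of plasma turbulence (see, e.g.,~\cite{Nas24}), and a statistical theory for them starts from such a state. The question is the kinetic counterpart of the ergodic problem for the randomly forced Navier--Stokes system~\cite{KS12}.

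Without the force, global smooth solutions were constructed by Degond~\cite{Deg86} in dimensions one and two and by Bouchut~\cite{Bou93} in dimension three. Convergence to equilibrium was studied in~\cite{BD95,HT16}, among many other works. These arguments use the decay of the free energy or the closeness to a known equilibrium, and neither is available for \eqref{eq:vpfp}.

Much less is known with the force. Bedrossian and Papathanasiou~\cite{BP22} constructed local strong solutions. The closest ergodic result is due to De Moor, Rodrigues and Vovelle~\cite{DRV18}. They proved exponential mixing for the \emph{linear} kinetic equation, without the field $E$, when the noise is small. One may also regard \eqref{eq:vpfp} as a McKean--Vlasov equation with common noise. The ergodic theorems of~\cite{Mai23,DMT24} for that class concern first-order dynamics with Lipschitz interactions, under convexity or smallness conditions, and~\cite{GGM26} treats strong divergence-free noise. To our knowledge, neither the existence nor the uniqueness of a stationary measure was known for \eqref{eq:vpfp}.

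Our method comes from the theory of white-forced PDEs on unbounded domains. Nersesyan and Zhao~\cite{NZ24} combined weighted Foia\c s--Prodi estimates with the coupling method of~\cite{Shi08,KS12}, and Gao~\cite{Gao26} gave a version of that method in which polynomial tail bounds suffice; see also~\cite{NZ24b,NP26}. Gao and Li~\cite{GL26} then treated viscous conservation laws on the line, whose nonlinearity loses a derivative and has no cancellation. They use weights to control the region near infinity, and they absorb the rest by pairing the dissipation with the smallness of a high-mode projection. The term $E\cdot\nabla_vf$ has the same two defects, and the velocity space is unbounded. We follow their scheme, with the projection acting on the electric field.

In this paper we prove existence, uniqueness and polynomial mixing of the stationary measure of \eqref{eq:vpfp}. Two further difficulties have to be overcome.

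First, friction compresses phase space, so the standard $L^p$ estimates for $f$ grow exponentially in time. The energy controls $E$ only in $L^2$, which is not enough to make use of hypoelliptic smoothing. We show that any gain over $L^2$ suffices (Lemma~\ref{lem:averaging}, stated with $L^{5/2}$), and that Coulomb repulsion provides such a gain on average in time (Lemma~\ref{lem:morawetz}). The first lemma uses the Fourier approach to velocity averaging of~\cite{BDe99}. The second uses the interaction Morawetz functional of~\cite{CKSTT}; related functionals for Vlasov--Poisson appear in~\cite{Per96,CH06}.

Second, the equation has no damping term that contracts differences of solutions. We use instead the mixing of a single particle in the random field (Lemma~\ref{lem:decay}).

We do not settle the three-dimensional problem. There the averaging argument needs $E\in L^q$ with $q>3$, and we have no such a priori bound. We also do not obtain an exponential rate, and the number of forced modes depends on $\nu$.

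Section~\ref{sec:main} states the results. Section~\ref{sec:coupling} treats well-posedness, the coupling criterion and the construction of the extension. Section~\ref{sec:FP} proves the Foia\c s--Prodi estimate, and Section~\ref{sec:energy} the energy estimates. The proof of the main theorem is completed in Section~\ref{sec:proof}. The appendix contains auxiliary inequalities.

\subsection*{Notation}
We write $\T^2=\R^2/\mathbb Z^2$, $z=(x,v)$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. The $L^p$ norm on $\T^2$ or on $\T^2\times\R^2$ is $\|\cdot\|_p$. For a function $g(x,v)$ let
\[
\rho_g=\int g\,dv,\qquad M_k(g)=\int\langle v\rangle^k|g|\,dz,\qquad E[g]=\mathcal K*\rho_g ,
\]
where $\mathcal K=\nabla G$ and $\Delta G=\delta_0-1$ on $\T^2$. The kernel $\mathcal K$ is odd, and $\mathcal K(x)=x/(2\pi|x|^2)+O(1)$ on $[-\frac12,\frac12]^2$.

Let $\cY$ be the separable Banach space with norm $\|g\|_\cY=\|g\|_2+M_2(g)$. For probability measures on $\cY$, the dual-Lipschitz distance $\|\lambda-\lambda'\|_L^*$ is the supremum of $|\int\varphi\,d(\lambda-\lambda')|$ over $\|\varphi\|_\infty+\mathrm{Lip}(\varphi)\le1$. Relative entropy is denoted by $\Ent(\cdot\,|\,\cdot)$. We use $\PP,\EE$ for the external noise and $\Pp,\Ee$ for the coupling.

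Unless stated otherwise, the constants $C,\gamma>0$ depend only on $\nu$ and on the number $\mathcal B$ in \eqref{H1}. Further dependence is shown by subscripts.

\section{Main result}\label{sec:main}

The force is
\[
\zeta(t,x)=\sum_{j=1}^Je_j(x)\beta_j(t),\qquad e_j\in C^\infty(\T^2;\R^2),
\]
where $\beta=(\beta_1,\dots,\beta_J)$ is a standard Brownian motion on the canonical space, with filtration $\cF_t$. The number $J$ is arbitrary. Our first assumption only names the size of the force:
\begin{equation}\label{H1}\tag{H1}
\sum_{j=1}^J\|e_j\|_{C^1}\le\mathcal B .
\end{equation}
Let $H_N$ be the space of gradients of real trigonometric polynomials with frequencies $k\in2\pi\mathbb Z^2$, $|k|\le N$. Our second assumption is that these modes are forced:
\begin{equation}\label{H2}\tag{H2}
H_N\subset\operatorname{span}\{e_1,\dots,e_J\}.
\end{equation}

The phase space is
\[
\cX=\Big\{f\ge0:\ \int f\,dz=1,\quad \cN(f):=\|f\|_4+M_6(f)<\infty\Big\},
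\]
with the metric of $\cY$. On $\cX$ we define the energy and a Lyapunov function by
\[
\cE(f)=1+\frac12\int|v|^2f\,dz+\frac12\|E[f]\|_2^2,\qquad \cV(f)=M_6(f)+\|f\|_4^6+\cE(f)^{12}.
\]
By Lemma~\ref{lem:interp},
\begin{equation}\label{eq:compare}
1\le\cN\le\cV\le C\cN^{24},\qquad \|E[f]\|_\infty\le C\cV(f)^{1/3}.
\end{equation}
The sets $\{\cV\le R\}$ are closed in $\cY$, by Fatou's lemma. We recall in Section~\ref{sec:wp} that \eqref{eq:vpfp} defines a Markov process $f_t$ in $\cX$. Its Markov operators on functions and on measures are denoted by $\fB_t$ and $\fB_t^*$.

\begin{theorem}\label{thm:main}
For any $\nu,\mathcal B>0$ there is $N=N(\nu,\mathcal B)$ such that, under \eqref{H1} and \eqref{H2}, the system \eqref{eq:vpfp} has a unique stationary probability measure $\mu$ on $\cX$. All moments of $\cV$ under $\mu$ are finite. For every $p\ge1$ there is a constant $C_p$, depending also on the fields $e_j$, such that
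\[
\|\fB_t^*\delta_{f_0}-\mu\|_L^*\le C_p\,\cV(f_0)^4(1+t)^{-p},\qquad t\ge0,\quad f_0\in\cX .
\]
\end{theorem}

\begin{remark}
The number $N$ does not depend on $p$, and no lower bound on the amplitudes of the forced modes is required.
\end{remark}

The proof rests on the following uniform bound. It needs no non-degeneracy, and it includes the unforced system.

\begin{theorem}\label{thm:moments}
Under \eqref{H1}, for all $m\ge1$, $t\ge0$ and $f_0\in\cX$,
\begin{equation}\label{eq:moments}
\EE\,\cV(f_t)^m\le C_m\big(e^{-\gamma t}\cV(f_0)^m+1\big).
\end{equation}
\end{theorem}

Taking the expectation in the energy identity \eqref{eq:energy} for a stationary solution gives the temperature of the stationary state.

\begin{corollary}
In Theorem~\ref{thm:main}, suppose that $\sum_j|e_j(x)|^2$ equals a constant $\mathcal P$. Then the $\mu$-average of $\int|v|^2f\,dz$ is $2+\mathcal P/(2\nu)$.
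\end{corollary}

\section{Coupling method}\label{sec:coupling}

\subsection{Well-posedness}\label{sec:wp}

We solve \eqref{eq:vpfp} path by path through its characteristics. No novelty is claimed here, but the estimates will be needed later.

Fix a continuous path $\beta$ with $\beta(0)=0$ and a measurable field $F(t,x)$ that is bounded on bounded time intervals. Let $B$ be a Brownian motion in $\R^2$, which represents the collisions. A particle obeys
\[
dX=V\,dt,\qquad dV=(F(t,X)-\nu V)\,dt+\sum_je_j(X)\,d\beta_j+\sqrt{2\nu}\,dB .
\]
The integrals against $\beta$ are defined by integration by parts. Equivalently, $W=V-\zeta(t,X)$ satisfies
\begin{equation}\label{eq:particle}
\dot X=W+\zeta,\qquad dW=\big[F-\nu(W+\zeta)-((W+\zeta)\cdot\nabla)\zeta\big]dt+\sqrt{2\nu}\,dB .
\end{equation}
For $F=0$ the coefficients are locally Lipschitz with linear growth. For general $F$, Girsanov's theorem gives weak existence and uniqueness.

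Let $S^F_{s,t}$ be the linear operator that maps the law of $(X_s,V_s)$ to the law of $(X_t,V_t)$. It depends only on $F$ and on the increments of $\beta$ over $[s,t]$. Adding $\sum_je_ju_j(t)$ to $F$ is the same as replacing $\beta$ by $\beta+\int_0^\cdot u$. For $T\ge1$ put $\fz=\sup_{t\le T}\|\zeta(t)\|_{C^1}$. Under $\PP$ we have $\EE e^{a\fz}\le C_{a,T}$ for every $a$, by \eqref{H1} and Jensen's inequality.

\begin{lemma}\label{lem:linear}
Let $t\le T$, $g\in\cY$ and $g_t=S^F_{0,t}g$.
\begin{enumerate}
\item[(i)] We have $\|g_t\|_p\le e^{2\nu t(1-1/p)}\|g\|_p$ for $1\le p\le\infty$. Moreover, $g_t^2\le e^{2\nu t}S^F_{0,t}(g^2)$ and $\int_0^T\|\nabla_vg_s\|_2^2\,ds\le C_T\|g\|_2^2$.
\item[(ii)] For $k=2,6$,
\[
M_k(g_t)\le C_Te^{C_T\fz}\Big(M_k(g)+\int_0^t\!\!\int|F|^k\,S^F_{0,s}|g|\,dz\,ds\Big).
\]
\item[(iii)] If $g\in\cX$ and $g_t'=S^{F'}_{0,t}g$, then
\[
\|g_t'-g_t\|_\cY^2\le C_T\sup_{s\le t}\big(\cN(g_s)+\cN(g_s')\big)^2\int_0^t\|F'-F\|_5^2\,ds .
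\]
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:linear}. A \emph{solution} of \eqref{eq:vpfp} is a curve $f_t=S^F_{0,t}f_0$ with $F(t)=E[f_t]$.

\begin{proposition}\label{prop:wp}
For every $f_0\in\cX$ and every continuous path $\beta$ there is a unique global solution $f_t=\Phi_t(f_0,\beta)\in\cX$. The map $\Phi_t$ is Borel and non-anticipating, and $\Phi_t(\cdot,\beta)$ is Lipschitz on each set $\{\cV\le R\}$.
\end{proposition}

\begin{proof}
Consider the map $F\mapsto E[S^F_{0,\cdot}f_0]$ on the fields with $\|F\|_\infty\le R$ on $[0,\tau]$. Take $R=Ce^{C\fz}\cN(f_0)$ with $C$ large, and $\tau R^6\le1$. By Lemma~\ref{lem:linear}(i),(ii) and Lemma~\ref{lem:interp}, the map preserves this set. By Lemma~\ref{lem:linear}(iii) and the bound $\|E[g]\|_5\le C\|g\|_\cY$, it is a contraction in $L^2(0,\tau;L^5)$ for small $\tau$. This gives a local solution, and Picard iteration gives its measurability.

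The norm $\|f_t\|_4$ grows at most exponentially. By \eqref{eq:E6}, $\int\rho|E|^6\le C\|f\|_4^4M_6(f)$. Hence Lemma~\ref{lem:linear}(ii) and Gronwall's inequality bound $M_6(f_t)$ on every finite interval, in terms of $\cN(f_0)$ and $\fz$. So the solution is global. Uniqueness and the Lipschitz property follow from Lemma~\ref{lem:linear} and Gronwall's inequality.
\end{proof}

For Brownian $\beta$, uniqueness and the independence of increments make $f_t$ a Markov process. If $F$ is adapted and $g_t=S^F_{0,t}g$, then
\begin{equation}\label{eq:ito}
d\langle g_t,\varphi\rangle=\Big\langle g_t,\Big[\partial_t+v\cdot\nabla_x+(F-\nu v)\cdot\nabla_v+\nu\Delta_v+\frac12\sum_j(e_j\cdot\nabla_v)^2\Big]\varphi\Big\rangle dt+\sum_j\langle g_t,e_j\cdot\nabla_v\varphi\rangle\,d\beta_j .
\end{equation}
To see this, average $\varphi(t,X_t,W_t+\sum_jy_je_j(X_t))$ over the particle. The result is adapted, absolutely continuous in $t$ and smooth in $y$, so the It\^o--Wentzell formula applies at $y=\beta(t)$. Identity \eqref{eq:ito} is the weak It\^o form of \eqref{eq:vpfp} when $F=E[f]$. We use it only with exponentials and polynomials in $v$ for which the moments involved are finite. Local martingales are removed by localization without further comment.

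\subsection{An abstract coupling criterion}

Fix an integer $T\ge1$. An \emph{extension} is a Markov chain $(\mathsf f_n,\mathsf f_n')$ in $\cX\times\cX$, driven by independent identically distributed random inputs, in which each component has transition operator $\fB_T$ given the joint past. Put
\[
d_n=\|\mathsf f_n-\mathsf f_n'\|_\cY,\qquad \cU(f,f')=\cV(f)^4+\cV(f')^4,\qquad \cU_n=\cU(\mathsf f_n,\mathsf f_n').
\]
The next statement is a variant of the criteria in~\cite{Shi08,Gao26}. We prove it because our phase space is not complete.

\begin{proposition}\label{prop:criterion}
Assume \eqref{eq:moments}. Suppose that there are an extension, a Borel set $\mathbf B$ on which $\cU$ is bounded, and a stopping time $\sigma\ge1$, such that the following hold for every $p\ge1$.

\textbf{Recurrence.} The hitting time $\tau$ of $\mathbf B$ satisfies $\Ee\tau^p\le C_p\,\cU_0$.

\textbf{Polynomial squeezing.} For initial points in $\mathbf B$,
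\[
d_n\le e^{-n/2}\ \text{ for }n<\sigma,\qquad \Pp(\sigma<\infty)\le\tfrac12,\qquad \Pp(\sigma=n)\le C_pn^{-p}.
\]
Then the conclusions of Theorem~\ref{thm:main} hold.
\end{proposition}

\begin{proof}
At time $\tau$ we start a cycle. It consists of waiting until $\sigma$ and, if $\sigma<\infty$, waiting for the next visit to $\mathbf B$, where a new cycle starts. Let $\ell_i$ be the length of the $i$th cycle if that cycle is started and is finite, and let $\ell_i=0$ otherwise. By \eqref{eq:moments}, $\sup_n\Ee\cU_n^2$ is bounded on $\mathbf B$. Hence, for a chain started in $\mathbf B$,
\[
\Ee\ell_1^p\le C_p\sum_n\Big(n^p\,\Pp(\sigma=n)+\Pp(\sigma=n)^{1/2}(\Ee\cU_n^2)^{1/2}\Big)\le C_p .
\]
The $i$th cycle is started with probability at most $2^{1-i}$. So $\Ee\ell_i^p\le2^{1-i}C_p$, and $\ell=\tau+\sum_i\ell_i$ satisfies $\Ee\ell^p\le C_p\cU_0$. For $n\ge\ell$ we have $d_n\le e^{-(n-\ell)/2}$. Therefore $\Ee\min(1,d_n)\le C_p\cU_0(1+n)^{-p}$.

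Write $t=nT+s$ with $s<T$, and apply this bound to the laws at time $s$. With \eqref{eq:moments} we obtain
\begin{equation}\label{eq:two-laws}
\|\fB_t^*\lambda-\fB_t^*\lambda'\|_L^*\le C_p(1+t)^{-p}\int\cV^4\,d(\lambda+\lambda').
\end{equation}
Taking $\lambda'=\fB_s^*\delta_{f_0}$ shows that $\fB_t^*\delta_{f_0}$ is Cauchy as $t\to\infty$. Let $\mu$ be its limit among probability measures on $\cY$. Since $\cV$, extended by $+\infty$, is lower semicontinuous, \eqref{eq:moments} shows that $\mu(\cX)=1$ and that all moments of $\cV$ are finite.

For $\varphi\in C_b(\cY)$, the function $\fB_s\varphi$ is bounded and is continuous on each closed set $\{\cV\le R\}$. The complements of these sets have uniformly small mass. By Tietze's theorem we may thus pass to the limit in $\int\fB_s\varphi\,d\fB_t^*\delta_{f_0}$, and $\mu$ is stationary. Now \eqref{eq:two-laws} with $\lambda'=\mu$ gives the rate. Uniqueness follows by dominated convergence.
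\end{proof}

\subsection{Construction of an extension}\label{sec:extension}

Fix an even function $\chi\in C_c^\infty(\R^2)$ supported in the unit disc, with $\chi(0)=1$. Let $\PN$ be the Fourier multiplier $\chi(k/N)$ on $\T^2$, and let $\QN=I-\PN$. Then $\PN E[g]\in H_N$ for every $g\in\cY$. We use a smooth multiplier because we need bounds for $\QN$ in $L^\infty$.

Let $f_0,f_0'\in\cX$ and $f_t=\Phi_t(f_0,\beta)$. Put $\Pi(y)=y/\max(1,|y|)$ for $y\in\R^2$. The \emph{auxiliary process} on $[0,T]$ is defined by
\begin{equation}\label{eq:aux}
\tilde f_t=S^{E[f]+D}_{0,t}f_0',\qquad D(t)=\Pi\big(\QN E[h_t]\big),\qquad h_t=\tilde f_t-f_t .
\end{equation}
Since $\Pi$ is bounded and $1$-Lipschitz, Lemma~\ref{lem:linear} shows that Picard iteration for $D$ converges on $[0,T]$. Thus \eqref{eq:aux} has a unique solution, and it is adapted.

By \eqref{H2} there is $u(t)\in\R^J$, depending linearly on $\PN E[h_t]$, such that
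\begin{equation}\label{eq:control}
\sum_je_ju_j(t)=-\PN E[h_t],\qquad |u(t)|\le C_e\|h_t\|_1\le C_e\min(2,\|h_t\|_\cY).
\end{equation}
Here $C_e$ depends on $N$ and on the fields $e_j$. Put $\tilde\beta=\beta+\int_0^\cdot u$. On the event
\[
\Omega_0=\Big\{\sup_{t\le T}\|\QN E[h_t]\|_\infty\le1\Big\}
\]
the field in \eqref{eq:aux} equals $E[\tilde f]+\sum_je_ju_j$. Hence
\begin{equation}\label{eq:identify}
\tilde f_T=\Phi_T(f_0',\tilde\beta)\qquad\text{on }\Omega_0 .
\end{equation}

By Lemma~\ref{lem:entropy}, the law of $\tilde\beta$ has a density $Z$ with respect to the Wiener measure $\PP$ on $[0,T]$, and
\begin{equation}\label{eq:cost}
\int Z\log Z\,d\PP\le\frac12\,\EE\int_0^T|u|^2dt\le2C_e^2T .
\end{equation}
We choose $Z$ jointly measurable in $(f_0,f_0')$ and the path. Given $\beta$, we \emph{accept} with probability $\min(1,1/Z(\tilde\beta))$, and in that case we set $\beta'=\tilde\beta$. Otherwise we draw $\beta'$ from the normalization of $(1-Z)_+\PP$. Then $\beta'$ is a Brownian motion, and the probability of rejection is the total variation distance between $Z\PP$ and $\PP$.

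One step of the extension is
\[
(f_0,f_0')\mapsto\big(\Phi_T(f_0,\beta),\Phi_T(f_0',\beta')\big),
\]
and the steps are repeated with independent inputs. This is the usual coupling through a change of measure; compare~\cite{KS12,BKS20,GL26}.

\section{Foia\c s--Prodi estimate}\label{sec:FP}

\subsection{Two Poincar\'e-type inequalities}

The first inequality says that the high modes of the field are small. Put $\eps_N=N^{-1/15}$.

\begin{lemma}\label{lem:QN}
For $N\ge1$,
\[
\|\QN E[g]\|_5\le C\eps_N\|g\|_\cY,\qquad
\|\QN E[g]\|_\infty\le C\min\big(\eps_N\cN(g),\ \|g\|_1^{1/6}\cN(g)^{5/6}\big),
\]
where $\cN(g)=\|g\|_4+M_6(g)$ also for signed $g$.
\end{lemma}

\begin{proof}
We have $\|E[g]\|_{H^{2/3}}\le C\|g\|_\cY$ by Lemma~\ref{lem:interp}. Since $H^{3/5}\subset L^5$ and $|1-\chi(k/N)|\le C\min(1,|k|/N)$, the first bound follows. The operator $\PN$ is convolution with a Schwartz kernel of integral one at scale $1/N$. Thus $\|\QN E\|_\infty\le C\min(N^{-1/5}\|E\|_{C^{1/5}},\|E\|_\infty)$, and \eqref{eq:Einfty} gives the second bound.
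\end{proof}

The second inequality replaces a compact embedding. Collisions control high frequencies in $v$, and free streaming turns high frequencies in $x$ into high frequencies in $v$.

\begin{lemma}\label{lem:averaging}
Let $F$ be adapted and put $H=1+\EE\int_0^1\|F\|_{5/2}^2\,dt$. For every $\eps>0$ and $g\in\cY$,
\[
\EE\|S^F_{0,1}g\|_2^2\le\eps\|g\|_2^2+C_\eps H^5\|g\|_1^2 .
\]
\end{lemma}

\begin{proof}
Let $g_t=S^F_{0,t}g$ and $\widehat g_t(k,\eta)=\int e^{-i(k\cdot x+\eta\cdot v)}g_t\,dz$. By Lemma~\ref{lem:linear}(i), for every path,
\begin{equation}\label{eq:basic}
\|g_1\|_2^2\le C\int_{1/2}^1\|g_t\|_2^2\,dt,\qquad \sup_{t\le1}\|g_t\|_2^2+\int_0^1\|\nabla_vg_t\|_2^2\,dt\le C\|g\|_2^2 .
\end{equation}
Let $R\ge1$ and $\lambda\ge8(1+\nu)R$. We split $\EE\int_{1/2}^1\|g_t\|_2^2\,dt$ by Plancherel's identity. The region $|\eta|>R$ contributes at most $CR^{-2}\|g\|_2^2$. The region $|\eta|\le R$, $|k|\le\lambda$ contributes at most $CR^2\lambda^2\|g\|_1^2$.

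It remains to treat $|\eta|\le R$, $|k|>\lambda$. Put
\[
\eta_s=e^{-\nu s}\eta+\frac{1-e^{-\nu s}}{\nu}\,k ,
\]
and define $\tau_k$ by $(1-e^{-\nu\tau_k})|k|=2\nu R$. Then $\tau_k\le4R/|k|\le1/2$. Also $|\eta_s|\le3R$ for $s\le\tau_k$, and $|\eta_{\tau_k}|\ge R$. For $s\le1/2$, the Jacobian of $\eta\mapsto\eta_s$ is at least $e^{-\nu}$.

Fix $t\in[1/2,1]$ and apply \eqref{eq:ito} on $[t-\tau_k,t]$ to $\varphi(r)=e^{-i(k\cdot x+\eta_{t-r}\cdot v)}$. This function is annihilated by $\partial_r+v\cdot\nabla_x-\nu v\cdot\nabla_v$. We obtain
\begin{align*}
\widehat g_t(k,\eta)={}&\widehat g_{t-\tau_k}(k,\eta_{\tau_k})-i\int_0^{\tau_k}\eta_s\cdot\widehat\Gamma_{t-s}(k,\eta_s)\,ds\\
&-\sum_j\int_{t-\tau_k}^t\big(e_j\cdot\nabla_vg_r\big)^{\wedge}(k,\eta_{t-r})\,d\beta_j(r)=:I_1+I_2+I_3,
\end{align*}
where
\[
\Gamma_t=Fg_t-\nu\nabla_vg_t-\frac12\sum_je_j\,(e_j\cdot\nabla_vg_t).
\]
Let $[I]$ denote the expectation of $|I|^2$, integrated over $t\in[1/2,1]$ and $|\eta|\le R$ and summed over $|k|>\lambda$.

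Since $|\eta_{\tau_k}|\ge R$, \eqref{eq:basic} gives $[I_1]\le CR^{-2}\|g\|_2^2$.

For $I_2$, the Cauchy--Schwarz inequality in $s$ gives
\[
[I_2]\le C\sum_{|k|>\lambda}R^2\tau_k^2\,\EE\int_0^1\|\widehat\Gamma_t(k,\cdot)\|_2^2\,dt\le CR^4\lambda^{-2/5}\,\EE\int_0^1\|\Gamma_t\|^2_{L^2_vH^{-4/5}_x}\,dt .
\]
On $\T^2$ we have $L^{10/9}\subset H^{-4/5}$, so $\|Fg_t\|_{L^2_vH_x^{-4/5}}\le C\|F\|_{5/2}\|g_t\|_2$. By \eqref{eq:basic}, $[I_2]\le CR^4\lambda^{-2/5}H\|g\|_2^2$.

For $I_3$, the It\^o isometry and $\tau_k\le4R/\lambda$ give
\[
[I_3]\le CR\lambda^{-1}\sum_j\EE\int_0^1\|e_j\cdot\nabla_vg_t\|_2^2\,dt\le CR\lambda^{-1}\|g\|_2^2 .
\]
Altogether,
\[
\EE\|g_1\|_2^2\le C\big(R^{-2}+R^4\lambda^{-2/5}H\big)\|g\|_2^2+CR^2\lambda^2\|g\|_1^2 .
\]
Choose $R$ large in terms of $\eps$, and then $\lambda=C_\eps H^{5/2}$.
\end{proof}

By freezing the past, the lemma also holds on $[n,n+1]$ for $\cF_n$-measurable $g$, with all expectations conditioned on $\cF_n$.

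\subsection{Foia\c s--Prodi estimate}

From now on $S_{s,t}=S^{E[f]}_{s,t}$ denotes the linear evolution in the field of the solution $f$. The next estimate holds for every path. It says that the difference $h_t$ in \eqref{eq:aux} follows this linear evolution, up to an error that is small for large $N$.

\begin{proposition}\label{prop:FP}
For a sufficiently large constant $C_T$, independent of $N$, put
\[
A=C_Te^{C_T\fz}\Big(\cN(f_0)+\cN(f_0')+\int_0^T\|E[f_t]\|_\infty^6\,dt\Big)^2 .
\]
Then, for all $t\le T$,
\begin{gather}
\|S_{0,t}h_0\|_\cY\le A\|h_0\|_\cY,\qquad \|h_t\|_\cY\le Ae^{\eps_NA}\|h_0\|_\cY,\label{eq:FP1}\\
\|h_T\|_\cY\le\|S_{0,T}h_0\|_\cY+\eps_NAe^{\eps_NA}\|h_0\|_\cY,\label{eq:FP2}\\
\|\QN E[h_t]\|_\infty\le A\min\big(\eps_N,\|h_t\|_\cY^{1/6}\big).\label{eq:FP3}
\end{gather}
\end{proposition}

\begin{proof}
Let $A_0\ge1$ be an expression of the same form as $A$ without the square. Since $|D|\le1$, Lemma~\ref{lem:linear}(i),(ii) shows that $A_0$ bounds $\cN(f_t)$, $\cN(\tilde f_t)$, $\cN(S_{0,t}f_0')$ and the norm of $S_{0,t}$ on $\cY$. Lemma~\ref{lem:QN} then gives \eqref{eq:FP3}.

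We have $h_t-S_{0,t}h_0=\tilde f_t-S_{0,t}f_0'$. The two terms on the right have the same initial datum, and their fields differ by $D$. Moreover $|D|\le|\QN E[h]|$. By Lemma~\ref{lem:linear}(iii) and Lemma~\ref{lem:QN}, after enlarging the constant in $A_0$,
\begin{equation}\label{eq:volterra}
\|h_t-S_{0,t}h_0\|_\cY^2\le\eps_N^2A_0^2\int_0^t\|h_s\|_\cY^2\,ds .
\end{equation}
Gronwall's inequality yields $\|h_t\|_\cY\le\sqrt2A_0\exp(T\eps_N^2A_0^2)\|h_0\|_\cY$. Inserting this into \eqref{eq:volterra} and taking $A\ge2TA_0^2$ proves \eqref{eq:FP1} and \eqref{eq:FP2}.
\end{proof}

\section{Energy estimate}\label{sec:energy}

\subsection{Energy and interaction Morawetz estimate}

Write $\cE_t=\cE(f_t)$ and $\mathbf j=\int vf\,dv$. By Lemma~\ref{lem:interp}, $\mathbf j$ is bounded in $L^2$ on bounded time intervals. The continuity equation $\partial_t\rho+\dv\mathbf j=0$ therefore gives $\frac{d}{dt}\frac12\|E\|_2^2=-\int E\cdot\mathbf j$. Together with \eqref{eq:ito} for $\varphi=|v|^2/2$, this yields
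\begin{equation}\label{eq:energy}
d\cE_t=\Big[2\nu-\nu\int|v|^2f\,dz+\frac12\sum_j\int\rho|e_j|^2dx\Big]dt+\sum_j\Big(\int e_j\cdot\mathbf j\,dx\Big)d\beta_j .
\end{equation}
The drift is at most $C$, and the quadratic variation grows at rate at most $C\cE_t$. Hence
\begin{equation}\label{eq:short}
\EE\,\cE_t^m\le C_m\cE_0^m,\qquad t\le1,\quad m\ge0 .
\end{equation}
The following lemma is where the repulsive sign of the interaction is used.

\begin{lemma}\label{lem:morawetz}
We have $\displaystyle\EE\int_0^1\|E[f_t]\|_{5/2}^4\,dt\le C\cE_0$.
\end{lemma}

\begin{proof}
For $0<r\le1/8$, let $a$ be the periodic function obtained by multiplying $(r^2+|x|^2)^{1/2}$ by a fixed even smooth cut-off, equal to $1$ for $|x|\le1/4$ and supported in $|x|<1/2$. Uniformly in $r$,
\begin{equation}\label{eq:a}
|\nabla a|\le C,\qquad \nabla^2a\ge-C\,\mathrm{Id},\qquad \nabla^2a(x)\ge\frac1{3r}\,\mathrm{Id}\quad\text{for }|x|\le r .
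\end{equation}
Consider
\[
\mathcal M=\iint(v-v')\cdot\nabla a(x-x')f(z)f(z')\,dz\,dz'=2\int\mathbf j\cdot(\nabla a*\rho)\,dx .
\]
It satisfies $|\mathcal M|\le C\cE$. We expand $a$ in a Fourier series and use \eqref{eq:ito} for $\rho$ and $\mathbf j$. There is no It\^o correction, because the Fourier coefficients of $\rho$ have finite variation. We obtain
\[
d\mathcal M=\Big[\iint\nabla^2a(x-x')(v-v')\cdot(v-v')\,f(z)f(z')\,dz\,dz'-\nu\mathcal M+\mathcal I\Big]dt+2\sum_j\Big(\int\rho\,e_j\cdot(\nabla a*\rho)\,dx\Big)d\beta_j ,
\]
where $\mathcal I=2\int\rho\,E\cdot(\nabla a*\rho)\,dx$. The double integral is at least $-C\cE$, and the stochastic integrands are bounded.

Since $\mathcal K$ is odd,
\[
\mathcal I=\iiint\mathcal K(x-y)\cdot\big[\nabla a(x-x')-\nabla a(y-x')\big]\rho(x)\rho(y)\rho(x')\,dx\,dy\,dx' .
\]
Take the representative of $x-y$ in $[-\frac12,\frac12]^2$, and let $n=(x-y)/|x-y|$. Up to a bounded error, the kernel in this integral is
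\[
\frac1{2\pi}\int_0^1\nabla^2a\big(y-x'+s(x-y)\big)n\cdot n\,ds .
\]
By \eqref{eq:a} it is always at least $-C$. It is at least $1/(6\pi r)$ when $x$ and $y$ both lie in the disc $B(x',r)$. By the Cauchy--Schwarz inequality,
\[
\mathcal I\ge\frac1{6\pi r}\int\rho(x')\Big(\int_{B(x',r)}\rho\Big)^2dx'-C\ge\frac{\Theta_r^2}{6\pi r}-C,\qquad \Theta_r:=\iint_{|x-y|\le r}\rho(x)\rho(y)\,dx\,dy .
\]
Integrating in time and using \eqref{eq:short}, we get
\begin{equation}\label{eq:theta}
\EE\int_0^1\Theta_r^2\,dt\le Cr\,\cE_0 .
\end{equation}

Finally, $H^{1/5}\subset L^{5/2}$, and the kernel of $(1-\Delta)^{-4/5}$ on $\T^2$ is at most $C|x|^{-2/5}$. Hence
\[
\|E\|_{5/2}^2\le C\|\rho\|_{H^{-4/5}}^2\le C\Big(1+\sum_{l\ge3}2^{2l/5}\Theta_{2^{-l}}\Big).
\]
Since $2/5<1/2$, the lemma follows from \eqref{eq:theta} and Minkowski's inequality in $L^2(dt\otimes\PP)$.
\end{proof}

Friction dissipates only the kinetic energy, but Lemma~\ref{lem:morawetz} controls the potential energy. The drift in \eqref{eq:energy} is at most $-2\nu\cE+\nu\|E\|_2^2+C$. For $m\ge1$, It\^o's formula, \eqref{eq:short} and the Cauchy--Schwarz inequality give
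\[
\EE\,\cE_1^m\le e^{-2\nu}\cE_0^m+C_m\,\EE\int_0^1\cE_t^{m-1}\big(1+\|E\|_2^2\big)dt\le e^{-2\nu}\cE_0^m+C_m\cE_0^{m-1/2}\le e^{-\nu}\cE_0^m+C_m .
\]
Iterating, we obtain
\begin{equation}\label{eq:energy-decay}
\EE\,\cE_t^m\le C_m\big(e^{-\nu t}\cE_0^m+1\big),\qquad t\ge0 .
\end{equation}

\subsection{$L^4$-estimate and weighted estimate}

Call an adapted field $F$ \emph{admissible} if $|F-E[f]|\le1$. For such a field, Lemmas~\ref{lem:averaging} and~\ref{lem:morawetz} give, for $\cF_n$-measurable $g\in\cY$,
\begin{equation}\label{eq:step}
\EE\big[\|S^F_{n,n+1}g\|_2^2\,\big|\,\cF_n\big]\le\eps\|g\|_2^2+C_\eps\,\cE_n^{5/2}\|g\|_1^2 .
\end{equation}

\begin{lemma}\label{lem:L4}
Let $F$ be admissible, $g\in\cX$ and $y_t=\|S^F_{0,t}g\|_4$. Then for $m\ge1$,
\[
\EE\,y_t^m\le C_me^{-\gamma t}\big(y_0^m+\cE_0^{2m}\big)+C_m .
\]
\end{lemma}

\begin{proof}
Let $g_n=S^F_{0,n}g$. By H\"older's inequality, $g_n^2\in\cY$ and $\|g_n^2\|_1\le y_n^{4/3}$. By Lemma~\ref{lem:linear}(i), $g_{n+1}^2\le e^{2\nu}S^F_{n,n+1}(g_n^2)$. So \eqref{eq:step} gives, for every $\eps>0$,
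\[
\EE[y_{n+1}^4\,|\,\cF_n]\le\eps y_n^4+C_\eps\,\cE_n^{5/2}y_n^{8/3}.
\]
We also have the pathwise bound $y_t\le Cy_n$ on $[n,n+1]$. For $m\ge4$, we use it on the factor $y_{n+1}^{m-4}$ and apply Young's inequality. This gives
\[
\EE[y_{n+1}^m\,|\,\cF_n]\le\eps y_n^m+C_{\eps,m}\,\cE_n^{2m}
\]
for every $\eps>0$. The case $1\le m<4$ follows from $m=4$ by Jensen's inequality. Take $\eps=1/2$, iterate, and use \eqref{eq:energy-decay}.
\end{proof}

Let $g\ge0$, $g_t=S^F_{0,t}g$ and $k\in\{2,6\}$. By \eqref{eq:ito} with $\varphi=\langle v\rangle^k$ and Young's inequality,
\begin{equation}\label{eq:weight}
dM_k(g_t)\le\Big[-\nu M_k(g_t)+C\int(1+|F|^k)g_t\,dz\Big]dt+dN_t ,
\end{equation}
where $N$ is a local martingale with $d\langle N\rangle_t\le CM_{k-1}(g_t)^2\,dt$.

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
The terms $\cE^{12}$ and $\|f\|_4^6$ in $\cV$ are handled by \eqref{eq:energy-decay} and Lemma~\ref{lem:L4}. Let $M=M_6(f_t)$. By \eqref{eq:E6},
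\[
\int\rho|E|^6dx\le C\|f\|_4^4\,\cE^3\le C\big(\|f\|_4^6+\cE^{12}\big).
\]
Also $M_5\le M^{5/6}$. So \eqref{eq:weight}, It\^o's formula and Young's inequality give
\[
\EE M^m\le e^{-\nu t/2}M_6(f_0)^m+C_m\int_0^te^{-\nu(t-s)/2}\,\EE\big(\|f_s\|_4^6+\cE_s^{12}\big)^m\,ds .
\]
This proves \eqref{eq:moments}, after decreasing $\gamma$.
\end{proof}

\subsection{Decay for the linear equation}

We first prove a local Doeblin condition. The steering argument is of the type used in~\cite{GW12}. We put it in feedback form because $\zeta$ is rough in time.

\begin{lemma}\label{lem:doeblin}
For every $L\ge1$ there is $\alpha_L>0$ with the following property. Suppose that $\sup_{t\le1}\|\zeta(t)\|_{C^1}\le L$ and $\int_0^1\|F\|_\infty^2\,dt\le L^2$. Then every $g\in L^1$ with $\int g=0$ satisfies
\[
\|S^F_{0,1}g\|_1\le\|g\|_1-\alpha_L\Big(\|g\|_1-2\int_{|v|>L}|g|\,dz\Big).
\]
\end{lemma}

\begin{proof}
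Take points $z,z'$ with $|v|,|v'|\le L$, and let $(X,W)$ solve \eqref{eq:particle} from $z$. Define $(\mathsf x,\mathsf w)$, starting from a representative of $z'-z$ with $|\mathsf x(0)|\le1$, by
\[
\dot{\mathsf x}=\mathsf w+\zeta(t,X+\mathsf x)-\zeta(t,X),\qquad \dot{\mathsf w}=-\frac{6\,\mathsf w}{1-t}-\frac{12\,\mathsf x}{(1-t)^2}.
\]
In the variables $s=-\log(1-t)$ and $\mathsf y=\mathsf x/(1-t)$, this becomes
\[
\partial_s\mathsf y=\mathsf y+\mathsf w+O(Le^{-s}|\mathsf y|),\qquad \partial_s\mathsf w=-12\,\mathsf y-6\,\mathsf w .
\]
The constant matrix has eigenvalues $-2$ and $-3$, and the perturbation is integrable in $s$. Hence $|\mathsf y|+|\mathsf w|\le C_L(1-t)^2$ and $|\dot{\mathsf w}|\le C_L$.

The process $(X+\mathsf x,W+\mathsf w)$ starts from $z'$ and equals $(X,W)$ at time $1$. It solves \eqref{eq:particle} with $B$ replaced by $B+\int_0^\cdot\vartheta$, where $|\vartheta|\le C_L(1+|W|+\|F\|_\infty)$. The mean of $\int_0^1|\vartheta|^2dt$ is at most $C_L$. By Lemma~\ref{lem:entropy}, the total variation norm of $S^F_{0,1}(\delta_z-\delta_{z'})$ is at most $2(1-\alpha_L)$ for some $\alpha_L>0$.

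Now put $b=\frac12\|g\|_1-\int_{|v|>L}|g|$. If $b\le0$, the claim follows from the $L^1$ contraction. Otherwise each of $g_+$ and $g_-$ dominates a function of mass $b$ supported in $|v|\le L$. Apply the previous bound to the difference of these two functions, and the $L^1$ contraction to the rest of $g$.
\end{proof}

\begin{lemma}\label{lem:decay}
For every $\theta>0$ there is $T_\theta$, depending only on $\theta,\nu,\mathcal B$, such that for all integers $T\ge T_\theta$, all $f_0\in\cX$ and all $g\in\cY$ with $\int g=0$,
\[
\EE\|S_{0,T}g\|_\cY\le\theta\,\cV(f_0)^2\|g\|_\cY .
\]
\end{lemma}

\begin{proof}
Let $g_n=S_{0,n}g$. We iterate \eqref{eq:step} with $\eps=1/2$, and we apply \eqref{eq:weight} with $k=2$ to $|g|$. Using \eqref{eq:compare}, \eqref{eq:moments} and $\|g_n\|_1\le\|g\|_1$, we obtain
\begin{equation}\label{eq:DF}
\EE\|g_n\|_\cY\le C\big(e^{-\gamma n}\|g\|_\cY+\cV(f_0)\|g\|_1\big).
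\end{equation}
This proves the lemma when $\cV(f_0)\ge Q:=2C/\theta$.

Assume now that $\cV(f_0)\le Q$ and $\|g\|_\cY=1$. Let $\Omega_n^L$ be the event that the hypotheses of Lemma~\ref{lem:doeblin} hold on $[n,n+1]$, for the field $E[f]$ and the increments of $\zeta$. By \eqref{eq:moments}, \eqref{eq:DF} and Chebyshev's inequality,
\[
1-\PP(\Omega_n^L)+\EE\int_{|v|>L}|g_n|\,dz\le C_Q/L\qquad\text{for all }n .
\]
Summing the inequality of Lemma~\ref{lem:doeblin} gives
\[
\sum_{l<n}\ONE_{\Omega_l^L}\Big(\|g_l\|_1-2\int_{|v|>L}|g_l|\,dz\Big)\le\frac1{\alpha_L}.
\]
The sequence $\|g_l\|_1$ is non-increasing and at most $1$. Therefore $\EE\|g_n\|_1\le(\alpha_Ln)^{-1}+C_Q/L$. Since $L$ is arbitrary, $\EE\|g_n\|_1\to0$, uniformly in the $f_0$ and $g$ considered.

Finally, apply \eqref{eq:DF} from time $n=\lfloor T/2\rfloor$, conditionally on $\cF_n$. By the Cauchy--Schwarz inequality,
\[
\EE\|g_T\|_\cY\le C_Qe^{-\gamma T/2}+C\big(\EE\,\cV(f_n)^2\big)^{1/2}\big(\EE\|g_n\|_1\big)^{1/2}.
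\]
The right-hand side tends to $0$ uniformly as $T\to\infty$.
\end{proof}

\subsection{Estimate for the auxiliary process}

We now fix the parameters of the extension and describe one step of it.

\begin{proposition}\label{prop:step}
There are $K,T,N$, depending only on $\nu$ and $\mathcal B$, with the following property. Under \eqref{H2}, each step of the extension carries a random variable $\xi$ such that, for all $p\ge1$:
\begin{enumerate}
\item[(a)] $\Ee\,\cU_1\le\frac12\cU_0+K/8$;
\item[(b)] $\Ee\xi\le-2+\cU_0/K$ and $\Ee|\xi|^p\le C_p\,\cU_0^p$;
\item[(c)] if $0<d_0\le1/2$, then $\Pp(d_1>e^\xi d_0)\le C_p\,\cU_0^p\,|\log d_0|^{-p}$;
\item[(d)] if $\cU_0\le K$, then $\Pp(d_1\le d_0/2,\ \cU_1\le K)\ge c$.
\end{enumerate}
The constants $C_p$ and $c>0$ may depend on the fields $e_j$.
\end{proposition}

\begin{proof}
\textbf{Step 1: choice of parameters.} The field $E[f]+D$ is admissible. By Theorem~\ref{thm:moments}, Lemma~\ref{lem:L4}, \eqref{eq:weight} and \eqref{eq:compare}, there is $C_*$, independent of $T$ and $N$, such that
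\begin{equation}\label{eq:Cstar}
\Ee\,\cU_1\le C_*\big(e^{-\gamma T}\cU_0+1\big),\qquad \EE\big[\cN(f_T)+\cN(\tilde f_T)\big]\le C_*\big(e^{-\gamma T}\cU_0+1\big).
\end{equation}
By \eqref{eq:compare}, choose $K\ge8C_*$ such that $\cN(f)+\cN(f')\le8C_*$ implies $\cU(f,f')\le K$. Put $\theta=1/(32K)$. Choose an integer $T\ge T_\theta$ with $Ke^{-\gamma T}\le1$. Then (a) holds.

By \eqref{eq:compare} and \eqref{eq:moments}, the variable $A$ of Proposition~\ref{prop:FP} satisfies
\begin{equation}\label{eq:Amoments}
\EE A^p\le C_{p,T}\,\cU_0^p,
\end{equation}
uniformly in $N$. Choose $N$ such that $\eps_NC_{1,T}\le\theta$.

\textbf{Step 2: proof of (b).} Let $\Lambda=\|S_{0,T}h_0\|_\cY/d_0$, with $\Lambda=0$ if $d_0=0$. In that last case $h\equiv0$ and the two components stay equal. By \eqref{eq:FP1} and Lemma~\ref{lem:decay}, $\Lambda\le A$ and $\EE\Lambda\le\theta\,\cU_0$. Define
\[
\xi=\log(\theta+\Lambda+\eps_NA)+\eps_NA .
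\]
By \eqref{eq:FP2},
\begin{equation}\label{eq:contract}
\|h_T\|_\cY\le(\Lambda+\eps_NA)e^{\eps_NA}d_0\le e^\xi d_0 .
\end{equation}
We have $|\xi|\le C+3A$, which gives the moment bound. Jensen's inequality and the bound $\log x\le-2+e^2x$ give
\[
\Ee\xi\le\log(3\theta\,\cU_0)+\theta\,\cU_0\le-2+24\theta\,\cU_0\le-2+\cU_0/K .
\]

\textbf{Step 3: proof of (c).} Let $\ell=|\log d_0|$. On the event $\{A\le\ell/20\}$, \eqref{eq:FP1} gives $\|h_t\|_\cY\le e^{2A}d_0\le d_0^{9/10}$. Then \eqref{eq:FP3} gives $\|\QN E[h_t]\|_\infty\le d_0^{-1/20+3/20}\le1$. So this event is contained in $\Omega_0$.

By \eqref{eq:control} and \eqref{eq:Amoments},
\[
\EE\int_0^T|u|^2dt\le C_e^2T\big(d_0^{9/5}+4\,\PP(A>\ell/20)\big)\le C_p\,\cU_0^{2p}\ell^{-2p}.
\]
By \eqref{eq:cost} and Pinsker's inequality, the probability of rejection is at most $C_p\cU_0^p\ell^{-p}$. If we accept and $A\le\ell/20$, then $d_1\le e^\xi d_0$ by \eqref{eq:identify} and \eqref{eq:contract}. This proves (c).

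\textbf{Step 4: proof of (d).} Let $\cU_0\le K$. Then $\EE(\Lambda+\eps_NA)\le2\theta K=1/16$. By \eqref{eq:Cstar} and Markov's inequality, the event
\[
\Omega_1=\big\{\Lambda+\eps_NA\le1/4,\quad \cN(f_T)+\cN(\tilde f_T)\le8C_*\big\}
\]
has probability at least $1/2$. By \eqref{eq:FP3}, $\Omega_1\subset\Omega_0$. If we accept and $\Omega_1$ occurs, then $d_1\le d_0/2$ by \eqref{eq:contract}, and $\cU_1\le K$.

Put $\kappa=2C_e^2T+1$. By \eqref{eq:cost}, $\EE\log^+Z(\tilde\beta)\le\kappa$, so $Z(\tilde\beta)\le e^{4\kappa}$ with probability at least $3/4$. Hence the probability that we accept and $\Omega_1$ occurs is at least $c=\frac14e^{-4\kappa}$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We verify the hypotheses of Proposition~\ref{prop:criterion} for the extension of Proposition~\ref{prop:step}. The set is
\[
\mathbf B=\big\{(f,f'):\ \cU(f,f')\le K,\ \ \|f-f'\|_\cY\le e^{-2L}\big\},
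\]
where $L\ge4$ is chosen in Section~\ref{sec:squeeze}. In this section the constants may depend on the fields $e_j$.

\subsection{Recurrence}

Fix any $L$. On $\{\cU\le K\}$ the distance $d_0$ is bounded. Repeated use of (d) therefore gives $n_0\ge1$ and $c_1\in(0,1)$ such that $\Pp(\tau\le n_0)\ge c_1$ whenever $\cU_0\le K$. By (a), $\Ee\,\cU_{n_0}\le\frac12\cU_0+K/4$ for all initial points.

Let $\Psi_n=1+c_1\cU_n/(4K)$. Then
\[
\Ee\big[\Psi_{n_0}\ONE_{\{\tau>n_0\}}\big]\le
\begin{cases}
1-c_1+c_1/4,&\cU_0\le K,\\[2pt]
1+\frac34\,c_1\cU_0/(4K),&\cU_0>K .
\end{cases}
\]
In both cases the right-hand side is at most $q\Psi_0$, for a constant $q<1$. By the Markov property, $\Pp(\tau>ln_0)\le q^l\Psi_0$ for all $l$. Hence $\Ee\tau^p\le C_p\cU_0$.

\subsection{Polynomial squeezing}\label{sec:squeeze}

Start the chain in $\mathbf B$, and let $\xi_i$ be the variable $\xi$ of the step from $i$ to $i+1$. Define
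\[
\sigma=\min\Big\{n\ge1:\ d_n>e^{\xi_{n-1}}d_{n-1}\ \text{ or }\ \sum_{i<n}\xi_i>L-\frac n2\Big\}.
\]
For $n<\sigma$ we have $d_n\le e^{-L-n/2}$. By \eqref{eq:moments}, $\sup_n\Ee\,\cU_n^p\le C_p$. Here and below $C_p$ does not depend on $L$.

By (c), the probability that $\sigma=n$ because of the first alternative is at most $C_p(L+n)^{-p}$.

For the second alternative, (a) and (b) give
\[
\cU_{i+1}\le\frac12\cU_i+\frac K8+\Delta_i',\qquad \xi_i\le-2+\frac{\cU_i}K+\Delta_i'',
\]
where $\Delta_i'$ and $\Delta_i''$ are martingale differences, bounded in every $L^p(\Pp)$. Summing the first inequality yields $\sum_{i<n}\cU_i\le2K+Kn/4+2\sum_{i<n}\Delta_i'$. Therefore
\[
\sum_{i<n}\xi_i\le2-n+\mathsf M_n,\qquad \mathsf M_n=\sum_{i<n}\Big(\Delta_i''+\frac2K\Delta_i'\Big).
\]
Burkholder's inequality gives $\Ee|\mathsf M_n|^{2p}\le C_pn^p$. Since $L\ge4$,
\[
\Pp\Big(\sum_{i<n}\xi_i>L-\frac n2\Big)\le\Pp\Big(\mathsf M_n>\frac{L+n}2\Big)\le C_p(L+n)^{-p}.
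\]

Thus $\Pp(\sigma=n)\le C_p(L+n)^{-p}$ for every $p$. Using this with $p=2$, we fix $L$ so large that $\Pp(\sigma<\infty)\le1/2$. All hypotheses of Proposition~\ref{prop:criterion} now hold, and Theorem~\ref{thm:main} is proved.\hfill$\Box$

\appendix
\section{Auxiliary results}

\subsection{Functional inequalities}

The velocity interpolation below is classical; see, e.g.,~\cite{LP91}.

\begin{lemma}\label{lem:interp}
For any function $g$,
\begin{gather*}
\|\rho_g\|_{3/2}\le C\|g\|_2^{2/3}M_2(g)^{1/3},\qquad \|\rho_g\|_{7/4}\le C\|g\|_4^{4/7}M_2(g)^{3/7},\\
\|\rho_g\|_{5/2}\le C\|g\|_4^{4/5}M_6(g)^{1/5},\qquad \Big\|\int vg\,dv\Big\|_2\le C\|g\|_4^{2/3}M_6(g)^{1/3}.
\end{gather*}
Moreover, $\|E[g]\|_5\le C\|E[g]\|_{H^{2/3}}\le C\|g\|_\cY$, and
\begin{equation}\label{eq:Einfty}
\|E[g]\|_{C^{1/5}}\le C\|\rho_g\|_{5/2},\qquad \|E[g]\|_\infty\le C\|\rho_g\|_1^{1/6}\|\rho_g\|_{5/2}^{5/6}.
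\end{equation}
For $f\in\cX$ and any field $D(x)$,
\begin{gather}
\int\rho_f|E[f]|^6dx\le C\|f\|_4^4M_2(f)^3\le C\|f\|_4^4\min\big(\cE(f)^3,M_6(f)\big),\label{eq:E6}\\
\|Df\|_2\le C\|D\|_5\,\cN(f),\qquad \int\rho_f|D|^2dx\le C\|D\|_5^2\,\cN(f).\label{eq:Df}
\end{gather}
\end{lemma}

\begin{proof}
For $l<k$ and $R>0$,
\[
\int|v|^l|g|\,dv\le CR^{l+2-2/p}\|g\|_{L^p_v}+R^{l-k}\int|v|^k|g|\,dv .
\]
Optimizing in $R$ at each $x$ and applying H\"older's inequality gives the first four bounds.

The $H^{2/3}$ bound follows from $L^{3/2}\subset H^{-1/3}$. The first bound in \eqref{eq:Einfty} follows from $W^{1,5/2}\subset C^{1/5}$. For the second, split the convolution at radius $r$ to get $\|E\|_\infty\le C(r^{-1}\|\rho\|_1+r^{1/5}\|\rho\|_{5/2})$, and optimize in $r$.

Next, $W^{1,7/4}\subset L^{14}$, so $\int\rho|E|^6\le\|\rho\|_{7/4}\|E\|_{14}^6\le C\|\rho\|_{7/4}^7$. This gives \eqref{eq:E6}.

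Finally, $\|Df\|_2\le\|D\|_5\|f\|_{L^{10/3}_xL^2_v}\le\|D\|_5\|\rho_f\|_{5/2}^{1/3}\|f\|_4^{2/3}$ and $\int\rho_f|D|^2\le\|\rho_f\|_{5/3}\|D\|_5^2$. These give \eqref{eq:Df}.
\end{proof}

\subsection{Entropy inequalities}

We use the following standard facts. Part (i) follows from Girsanov's theorem, localization and weak uniqueness. For part (ii), see~\cite[Section~2.4]{Tsy09}.

\begin{lemma}\label{lem:entropy}
\begin{enumerate}
\item[(i)] If $B$ is a Brownian motion and $\vartheta$ is progressively measurable, then the entropy of the law of $B+\int_0^\cdot\vartheta$ relative to the Wiener measure is at most the mean of $\frac12\int|\vartheta|^2dt$. The same bound holds for the entropy of the law of a solution of \eqref{eq:particle} driven by $B+\int_0^\cdot\vartheta$, relative to that of a solution driven by $B$ with the same initial law.
\item[(ii)] For probability densities $p,q$ with $\mathsf H=\Ent(p\,|\,q)$,
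\[
\int(\sqrt p-\sqrt q)^2\le\mathsf H,\qquad \frac12\|p-q\|_1\le\min\Big(\sqrt{\mathsf H/2},\ 1-\frac12e^{-\mathsf H}\Big).
\]
\end{enumerate}
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:linear}}\label{app:linear}

Gronwall's inequality for \eqref{eq:particle} gives
\[
|V_t|\le C_Te^{C_T\fz}\Big(1+|V_0|+\int_0^t|F(s,X_s)|\,ds+\sup_{s\le T}|B_s|\Big),
\]
which proves (ii).

For a probability density $g$, let $g_t'=S^{F'}_{0,t}g$ and $D=F'-F$. By Lemma~\ref{lem:entropy}(i),
\begin{equation}\label{eq:KL}
\Ent(g_t'\,|\,g_t)\le\frac1{4\nu}\int_0^t\!\!\int\rho_{g_s'}|D|^2\,dx\,ds .
\end{equation}
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:entropy}(ii),
\[
M_2(g_t'-g_t)^2\le2\big(M_4(g_t)+M_4(g_t')\big)\Ent(g_t'\,|\,g_t).
\]
Together with \eqref{eq:Df}, this proves the $M_2$ part of (iii).

Now assume that $F,F'$ are smooth and $g\in C_c^\infty$. The change of variables $w=v-\zeta(t,x)$ preserves Lebesgue measure and the operator $\nabla_v$. The drift of \eqref{eq:particle} has divergence $-2\nu$ in $(x,w)$. Thus, in these variables, $g_t$ equals $e^{2\nu t}$ times the average over $B$ of $g$ composed with the inverse stochastic flow. In particular, $g_t$ is smooth and decays rapidly.

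Jensen's inequality in this representation gives the first two bounds in (i). Integration by parts in the Fokker--Planck equation of \eqref{eq:particle} gives
\[
\frac d{dt}\|g_t\|_2^2=2\nu\|g_t\|_2^2-2\nu\|\nabla_vg_t\|_2^2,
\]
and hence the third. The difference $r=g'-g$ solves the same linear equation with the source $-\dv_v(Dg')$. Moving the derivative onto $r$ and absorbing it by the dissipation, we get
\begin{equation}\label{eq:r}
\|r_t\|_2^2\le C_T\int_0^t\|Dg_s'\|_2^2\,ds .
\end{equation}

For bounded $F,F'$, take smooth approximations that converge boundedly almost everywhere. The laws at each time have densities, by Girsanov's theorem. By \eqref{eq:KL} and dominated convergence, the approximate solutions converge in $L^1$. They also converge in $L^2$, because they are uniformly bounded. So (i) and \eqref{eq:r} persist, and they extend to general $g$ by density. Finally, \eqref{eq:r} and \eqref{eq:Df} give the $L^2$ part of (iii).\hfill$\Box$

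\begin{thebibliography}{CKSTT04}

\bibitem[BP22]{BP22} J. Bedrossian and S. Papathanasiou. The Vlasov--Poisson and Vlasov--Poisson--Fokker--Planck systems in stochastic electromagnetic fields: local well-posedness. arXiv preprint, 2022.

\bibitem[Bou93]{Bou93} F. Bouchut. Existence and uniqueness of a global smooth solution for the Vlasov--Poisson--Fokker--Planck system in three dimensions. \emph{J. Funct. Anal.}, 111:239--258, 1993.

\bibitem[BDe99]{BDe99} F. Bouchut and L. Desvillettes. Averaging lemmas without time Fourier transform and application to discretized kinetic equations. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 129:19--36, 1999.

\bibitem[BD95]{BD95} F. Bouchut and J. Dolbeault. On long time asymptotics of the Vlasov--Fokker--Planck equation and of the Vlasov--Poisson--Fokker--Planck system with Coulombic and Newtonian potentials. \emph{Differential Integral Equations}, 8:487--514, 1995.

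\bibitem[BKS20]{BKS20} O. Butkovsky, A. Kulik, and M. Scheutzow. Generalized couplings and ergodic rates for SPDEs and other Markov models. \emph{Ann. Appl. Probab.}, 30:1--39, 2020.

\bibitem[CH06]{CH06} M. Chae and S.-Y. Ha. New Lyapunov functionals of the Vlasov--Poisson system. \emph{SIAM J. Math. Anal.}, 37:1709--1731, 2006.

\bibitem[CKSTT04]{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao. Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$. \emph{Comm. Pure Appl. Math.}, 57:987--1014, 2004.

\bibitem[Deg86]{Deg86} P. Degond. Global existence of smooth solutions for the Vlasov--Fokker--Planck equation in 1 and 2 space dimensions. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 19:519--542, 1986.

\bibitem[DMT24]{DMT24} F. Delarue, R. Maillet, and E. Tanr\'e. Ergodicity of some stochastic Fokker--Planck equations with additive common noise. arXiv:2405.09950, 2024.

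\bibitem[DRV18]{DRV18} S. De Moor, L. M. Rodrigues, and J. Vovelle. Invariant measures for a stochastic Fokker--Planck equation. \emph{Kinet. Relat. Models}, 11:357--395, 2018.

\bibitem[Gao26]{Gao26} P. Gao. Polynomial mixing for the white-forced hyperviscous Burgers equation on the whole line. \emph{J. Differential Equations}, 480:114617, 2026.

\bibitem[GL26]{GL26} P. Gao and L. Li. Polynomial mixing for stochastic viscous conservation law equation on the whole line. arXiv preprint, August 2026.

\bibitem[GGM26]{GGM26} B. Gess, R. S. Gvalani, and A. Martini. Ergodicity for SPDEs driven by divergence-free transport noise. arXiv:2601.22056, 2026.

\bibitem[GW12]{GW12} A. Guillin and F.-Y. Wang. Degenerate Fokker--Planck equations: Bismut formula, gradient estimate and Harnack inequality. \emph{J. Differential Equations}, 253:20--40, 2012.

\bibitem[HT16]{HT16} F. H\'erau and L. Thomann. On global existence and trend to the equilibrium for the Vlasov--Poisson--Fokker--Planck system with exterior confining potential. \emph{J. Funct. Anal.}, 271:1301--1340, 2016.

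\bibitem[KS12]{KS12} S. Kuksin and A. Shirikyan. \emph{Mathematics of Two-Dimensional Turbulence}. Cambridge University Press, 2012.

\bibitem[LP91]{LP91} P.-L. Lions and B. Perthame. Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system. \emph{Invent. Math.}, 105:415--430, 1991.

\bibitem[Mai23]{Mai23} R. Maillet. A note on the long time behaviour of stochastic McKean--Vlasov equations with common noise. arXiv:2306.16130, 2023.

\bibitem[Nas24]{Nas24} M. L. Nastac, R. J. Ewart, W. Sengupta, A. A. Schekochihin, M. Barnes, and W. D. Dorland. Phase-space entropy cascade and irreversibility of stochastic heating in nearly collisionless plasma turbulence. \emph{Phys. Rev. E}, 109:065210, 2024.

\bibitem[NP26]{NP26} V. Nersesyan and T. Pan. Polynomial mixing for the weakly damped stochastic nonlinear Schr\"odinger equation on the whole space. arXiv:2609.08935, 2026.

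\bibitem[NZ24a]{NZ24} V. Nersesyan and M. Zhao. Exponential mixing for the white-forced complex Ginzburg--Landau equation in the whole space. \emph{SIAM J. Math. Anal.}, 56:3646--3678, 2024.

\bibitem[NZ24b]{NZ24b} V. Nersesyan and M. Zhao. Polynomial mixing for the white-forced Navier--Stokes system in the whole space. arXiv:2410.15727, 2024.

\bibitem[Per96]{Per96} B. Perthame. Time decay, propagation of low moments and dispersive effects for kinetic equations. \emph{Comm. Partial Differential Equations}, 21:659--686, 1996.

\bibitem[Shi08]{Shi08} A. Shirikyan. Exponential mixing for randomly forced partial differential equations: method of coupling. In \emph{Instability in Models Connected with Fluid Flows II}, pages 155--188. Springer, 2008.

\bibitem[Tsy09]{Tsy09} A. B. Tsybakov. \emph{Introduction to Nonparametric Estimation}. Springer, 2009.

\end{thebibliography}
\end{document}
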